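\documentclass{amsart}
\usepackage{fullpage,amssymb}
\newcommand{\pu}{\mathcal{U}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\pw}{\mathcal{W}}
\newcommand{\bo}{\mathcal{O}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\title{Universality of rational Painlev\'e-II functions at a separatrix crossing for non-integrable wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Buckingham and Miller found that, near a separatrix crossing, certain reflectionless solutions of the semiclassical sine-Gordon equation break up into kinks whose positions are given by rational Painlev\'e-II functions. They then computed the large-degree asymptotics of these functions in order to continue the pattern to later times. We prove that the pattern does not depend on integrability. It occurs in the true Cauchy problem at every transversal crossing, for a general class of nonlinear Klein-Gordon equations with periodic or double-well potential. Our estimates allow the degree to grow as the semiclassical parameter $\epsilon$ tends to zero. Outside an explicit cusp they hold up to degrees of order $\epsilon^{-1}$, that is, for times independent of $\epsilon$. As consequences we obtain a universal algebraic law for the modulation outside the cusp, and we show that the tritronqu\'ee solution of Painlev\'e-I appears along one side of it.
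\end{abstract}
\maketitle

\section{Introduction}
This paper is about the part played by the rational solutions of the Painlev\'e-II equation
\begin{equation}\label{PII}
p''=2p^3+\tfrac23yp-\tfrac23m
\end{equation}
in the limit $\epsilon\downarrow0$ of the nonlinear Klein-Gordon problem
\begin{equation}\label{KG}
\epsilon^2u_{tt}-\epsilon^2u_{xx}+V'(u)=0,\qquad u(x,0)=F(x),\qquad \epsilon u_t(x,0)=G(x).
\end{equation}
These solutions are the functions $\pp_m$ generated by
\begin{equation}\label{recursion}
\pu_0:=1,\qquad \pu_{m+1}:=-\frac y6\,\pu_m-\frac{(\pu_m')^2}{\pu_m}+\frac12\,\pu_m'',\qquad \pp_m:=\frac{\pu_m'}{\pu_m}.
\end{equation}

For a short time, $u(x,\cdot)$ follows an orbit of the oscillator $K''+V'(K)=0$. This description fails at a point $x$ where the curve $(F(x),G(x))$ crosses a separatrix of the oscillator. For the sine-Gordon equation, Buckingham and Miller \cite{BM12} discovered what replaces it. In a region of width $\bo(\epsilon^{2/3})$ and duration $\bo(\epsilon\log\epsilon^{-1})$ there is a grid of superluminal kinks, the $m$th of which follows the graph of $-\log|\pu_m|$. Their proof uses inverse scattering and treats a bounded number of kinks. It applies to \emph{fluxon condensates}, which are reflectionless solutions approximating even, bell-shaped data with $F=0$ along a special sequence of values of $\epsilon$. Since superluminal wavetrains are unstable \cite{JMMP}, a theorem on condensates does not transfer directly to the Cauchy problem.

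In \cite[\S1]{BM14} the same authors pose the problem of matching this grid to the dynamics at larger times, and they give it as their reason for studying $\pu_m$ as $m\to\infty$. They show that the poles of $\pp_m$, divided by $(m-\frac12)^{2/3}$, fill a curvilinear triangle. The triangle meets the real axis in $[-y_c,y_e]$, where
\[
y_c:=(9/2)^{2/3},\qquad y_e\approx1.445 .
\]
The function $\pp_m$ is asymptotically algebraic outside the triangle and elliptic inside it \cite{BM14}. It is trigonometric at the edge point $y_e$, and it is described by the tritronqu\'ee solution of Painlev\'e-I at the corner $-y_c$ \cite{BM15}.

Two questions arise. Is the grid a feature of sine-Gordon alone, or is it universal among wave equations, in the sense that Dubrovin \cite{Dubrovin} proposed for gradient catastrophes? And does the wave equation follow the rational functions long enough for their large-degree behavior to be seen? We prove that the grid is universal and that the large-degree behavior is seen. We know of no earlier result of this kind at a separatrix for a non-integrable equation, or for the true sine-Gordon Cauchy problem with general data. The work of Lu and Miller \cite{LuM} concerns condensates at a different critical point.

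\subsection{Results}\label{sec:results}
Let $V$ be real-analytic and bounded below on $\mathbb R$, with $V(0)=V'(0)=0$ and $V''(0)=-1$. We assume that for some $\omega>0$ one of the following holds:
\begin{itemize}
\item[(P)] $V$ has period $\omega$, and $V<0$ on $(0,\omega)$;
\item[(H)] $V$ is even, $V<0$ on $(0,\omega)$, and $V(\omega)=0<V'(\omega)$.
\end{itemize}
The two orbits leaving the saddle $0$ are $k(\pm e^s)$, where $k(\zeta)=\zeta+\bo(\zeta^2)$ is real-analytic on $\mathbb R$. They determine constants $B\ne0$ and $M>0$ by
\begin{equation}\label{BM}
k(\zeta)=k(\pm\infty)-\frac{B}{2\zeta}+\bo(\zeta^{-2}),\quad\zeta\to\pm\infty,\qquad M:=\int_{\mathbb R}\Big(\frac{d}{ds}k(\pm e^s)\Big)^2ds .
\end{equation}
For sine-Gordon, with $u$ shifted by $\pi$, we have $V=\cos u-1$, $k=4\arctan(\zeta/4)$, $B=32$ and $M=8$. For the $\phi^4$ equation we have $V=\frac14u^4-\frac12u^2$, $k=\zeta/(1+\zeta^2/8)$, $B=-16$ and $M=\frac43$.

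Let $F\in C^2(\mathbb R)$ and $G\in C^1(\mathbb R)$ be real, so that \eqref{KG} has a unique global $C^2$ solution. Suppose that $F$ and $G$ are analytic near $x=0$ and cross the separatrix transversally there. After a shift of $u$ by a period in case (P), this means that
\begin{equation}\label{crossing}
(F(0),G(0))=(k(\zeta_*),\zeta_*k'(\zeta_*)),\quad\zeta_*\ne0,\qquad \nu:=\frac{d}{dx}\Big(\tfrac12G^2+V(F)\Big)\Big|_{x=0}\neq0 .
\end{equation}
These hypotheses are in force throughout. With
\begin{equation}\label{scaling}
\delta:=\Big|\frac{6\nu\epsilon}{M}\Big|^{2/3},\qquad y:=-\frac{6\nu x}{M\delta},\qquad T:=\frac t\epsilon,
\end{equation}
the equation becomes
\begin{equation}\label{KGs}
u_{TT}-\delta u_{yy}+V'(u)=0 .
\end{equation}
Our basic formula is
\begin{equation}\label{zeta}
u\approx\sum_{m\ge0}k(\zeta_m),\qquad \zeta_m:=\zeta_*\Big(\frac{M\delta}{B}\Big)^m\pu_m(y)\,e^{T}.
\end{equation}
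Its $m$th term is a kink centered on the curve
\begin{equation}\label{Tm}
T=T_m(y):=m\log\frac{|B|}{M\delta}-\log|\zeta_*\pu_m(y)|,
\end{equation}
whose slope is $-\pp_m(y)$. Apart from scalings and shifts, these curves depend neither on the equation nor on the data.

Theorem~\ref{thm:inner} in \S\ref{sec:inner} proves \eqref{zeta} for the first $n$ kinks, where $n$ may be as large as a constant times $\log\epsilon^{-1}/\log\log\epsilon^{-1}$. It excludes only thin strips around the real zeros of $\pu_1,\dots,\pu_n$, whose total width in $y$ tends to zero. At such a zero two kinks collide, and Theorem~\ref{thm:collision} identifies the limiting profile of the first collision at each of these points.

Theorem~\ref{thm:outer} in \S\ref{sec:outer} is the matching result. It shows that in the region $|y|>y_cm^{2/3}$ the rational functions continue to give the slope and spacing of the kinks, in a neighborhood of the crossing that does not shrink with $\epsilon$. The degree $m$ then runs up to order $\epsilon^{-1}$. In the original variables the region is asymptotically
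\begin{equation}\label{tb}
0\le t<t_b(x):=\Big(\frac{8|\nu|}{27M}\Big)^{1/2}|x|^{3/2}\log\frac1{|x|},
\end{equation}
and there the local energy obeys a universal cubic equation (Corollary~\ref{cor:cubic}). On the side $y<0$ the region extends to the corner of the triangle, where the poles of $\pp_m$ begin. Our error bound degrades only polynomially at the corner, so the tritronqu\'ee solution appears in the solution of \eqref{KG} itself (Corollary~\ref{cor:PI}).

The results have three limitations. We do not describe the thin strips after a collision has taken place, as \cite{BM12} does for condensates. On the side $y>0$, Theorem~\ref{thm:outer} stops at $y_c$ and does not reach $y_e$. Inside the cusp we do not reach times independent of $\epsilon$, so the matching to hyperelliptic waves envisaged for sine-Gordon in \cite{BM14} remains open.

A formal argument shows why Painlev\'e-II should appear. The local energy
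\begin{equation}\label{energy}
\en:=\tfrac12u_T^2-\tfrac12\delta u_y^2+V(u)\qquad\text{satisfies}\qquad \en_T=\delta\,(u_Tu_{yy}-u_yu_{Ty}).
\end{equation}
Suppose that $u$ is a train of kinks $k(\zeta_m)$, with $\zeta_m$ equal to $e^T$ times an unknown function of $y$. Between two kinks, $u$ differs from a saddle by about $\zeta_m-B/(2\zeta_{m-1})$, so $\en\approx B\zeta_m/\zeta_{m-1}$. Call this value $M\delta w_m$, and put $p_m=\partial_y\log\zeta_m$. By \eqref{energy}, $\en$ increases by $M\delta p_m'$ across the $m$th kink. Hence
\begin{equation}\label{Toda}
p_m=p_{m-1}+\frac{w_m'}{w_m},\qquad w_{m+1}=w_m+p_m',\qquad p_0=0,\qquad w_1=-\frac y6,
\end{equation}
where the starting values come from \eqref{crossing}. This is the Toda lattice, and the solution is $p_m=\pp_m$.

The ingredients of this argument have a history. The link between the rational solutions and the Toda lattice is classical \cite{Kametaka}. Passing from one kink to the next is a field-theoretic version of the separatrix map \cite{ZF}. Exponential lattices are known to govern slow kinks joining \emph{stable} vacua, both formally \cite{HJL} and rigorously \cite{JKL,JL}. In our problem, however, the Cauchy problem advances in the lattice index. Each step of \eqref{Toda} loses two derivatives, and during each step the wave equation can amplify errors by a factor $\delta^{-1}$. We deal with this by constructing an exact holomorphic return map for \eqref{KGs} in \S\ref{sec:sections}, and then iterating it on shrinking complex domains. Shrinking domains are the device of the abstract Cauchy-Kovalevskaya theorem \cite{Ovs}, and they were used in \cite{DS} to justify modulation equations.

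\subsection{Notation}
The letters $C$ and $c$ denote large and small positive constants. They may change from line to line, also when they occur as exponents. Unless stated otherwise, they and the constants implied by $\bo$ depend only on $V$, $F$, $G$ and the number $a$ fixed in \S\ref{sec:prelim}. The parameter $\Lambda$ is always large, so constant factors can be absorbed in $\Lambda^C$. We write $\mathcal Z_n$ for the set of complex zeros and poles of $\pu_1,\dots,\pu_n$, with $\mathcal Z_0:=\emptyset$. For power series, $f\ll g$ means that each coefficient of $f$ is bounded in modulus by the corresponding coefficient of $g$.

\section{Kinks and Sections}\label{sec:sections}
\subsection{The rational functions and the separatrix}\label{sec:prelim}
We use two standard facts; see \cite[\S1]{BM14} and \cite{FOU}. First, $\pu_m$ is, up to scaling, the ratio of the $m$th and $(m-1)$st Yablonskii-Vorob'ev polynomials. These are coprime, have simple zeros, and have degrees $m(m\pm1)/2$. Thus $\pp_m$ is a sum of $m^2$ terms $\pm(y-y_j)^{-1}$, and $\mathcal Z_n$ has at most $n^3$ points. Second, with $\pw_m:=\pu_m/\pu_{m-1}$, one has $\pu_m''+(2\pw_m+y/3)\,\pu_m=0$ for $m\geq1$.

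The second fact and \eqref{recursion} show that $(p_m,w_m)=(\pp_m,\pw_m)$ solves \eqref{Toda}, and they give the first of the identities
\begin{equation}\label{identities}
\pp_m^2+\pw_m+\pw_{m+1}=-\frac y3,\qquad \pw_m(\pp_m+\pp_{m-1})=-\frac{2m-1}{6},\qquad m\ge1 .
\end{equation}
The second identity follows by induction. Indeed, by \eqref{Toda}, the increment of its left side from $m$ to $m+1$ is the derivative of the left side of the first.

The analytic stable and unstable manifold theorem shows that $k$ is analytic at $\zeta=0$ and analytic in $1/\zeta$ at $\pm\infty$. The constants in \eqref{BM} do not depend on the sign. In case (H) this is because $k$ is odd. In case (P) it is because $k(-e^s)+\omega$ is a time reversal of $k(e^s)$. In both cases $V(\cdot+k(\pm\infty))=V$.

Fix $a\in(0,\min\{1,|\zeta_*|\})$ so small that $k'>0$ on $[-a,a]$ and $k(a)-k(-a)<\omega$. For $\sigma=\pm1$ put
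\[
K_\sigma(s):=k(\sigma ae^s),\qquad M_\sigma:=\int_0^\infty K_\sigma'(s)^2\,ds .
\]
If $\kappa_0$ is small and $s_0$ is large, then $K_\sigma$ is holomorphic, with imaginary part as small as we please, on
\[
\mathcal S:=\{\Re s>-1,\ |\Im s|<\kappa_0\}\cup\{\Re s>s_0,\ |\Im s|<2\}.
\]
We also fix a sufficiently small $\kappa<\kappa_0/4$, such that in particular $K_\sigma$ is univalent for $|s|\le\kappa$.

For given $y$, an \emph{exit time} is a time $T$ at which $u$ crosses an endpoint of $[k(-a),k(a)]$ in the outward direction. In case (P) the interval is taken modulo $\omega$. We let $\tau_0(y)$ be the last negative exit time of the solution of \eqref{KG}, and $\tau_1(y)<\tau_2(y)<\cdots$ the subsequent ones. These are the exact positions of the kinks. Their existence is part of what we prove.

\subsection{Section data}
A real or holomorphic solution of \eqref{KGs} has \emph{section data} $(\sigma,\tau,w)$ if on the curve $T=\tau(y)$ it satisfies
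\begin{equation}\label{section}
u=K_\sigma(0),\qquad u_T=K_\sigma'(0)\left(\frac{1+2\delta(Mw-M_\sigma p')/K_\sigma'(0)^2}{1-\delta p^2}\right)^{1/2},\qquad p:=-\tau'.
\end{equation}
In case (P) we allow a multiple of $\omega$ to be subtracted from $u$ first. Since $u_y=pu_T$ on the curve, the second condition says that $u_T$ is near $K_\sigma'(0)$ and that
\begin{equation}\label{sectionenergy}
\en=\delta(Mw-M_\sigma p').
\end{equation}
In the coordinates $(s,y)$, where $s:=T-\tau(y)$, equation \eqref{KGs} reads
\begin{equation}\label{KGD}
u_{ss}-\delta\mathcal Du+V'(u)=0,\qquad\mathcal D:=(\partial_y+p\,\partial_s)^2 .
\end{equation}
The problem \eqref{section}, \eqref{KGD} involves $\tau$ only through $p$. We shall solve it with the following linear estimate, which is proved in \S\ref{app:linear}.

\begin{lemma}\label{lem:linear}
Let $\mathcal R\ni0$ be a convex domain in $\mathbb C$ of diameter at most $d$, where $d\ge1$, and let $D=\{|y-y_0|<\rho\}$. Let $p$ be holomorphic on $D$ with $\delta d(|p|^2+|p'|)\le\frac12$. Let $g$ be holomorphic on $\mathcal R\times D$ with $|g|\le\hat g(s)$. Suppose that $-\Re s\le A$ and $\int_{[0,s]}\hat g\,|ds'|\le A$ for all $s\in\mathcal R$. Put
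\[
\Omega:=\{(s,y):s\in\mathcal R,\ |y-y_0|<\rho-\delta^{1/4}|s|\},\qquad\|f\|:=\sup_\Omega|e^{-s}f| .
\]
If $\delta$ is smaller than an absolute constant, then for each holomorphic $f$ on $\Omega$ with $\|f\|<\infty$ the problem
\[
v_{ss}-\delta\mathcal Dv-(1+g)v=f,\qquad v=v_s=0\text{ at }s=0,
\]
has a unique holomorphic solution on $\Omega$, and $\|v\|\le C(A)\,d\,\|f\|$.
\end{lemma}

\subsection{Passage by a saddle}
In this subsection and the next, $\delta$ is a free parameter, $y_0\in\mathbb C$, and we assume that
\begin{equation}\label{standing}
\delta\le c,\qquad\log\delta^{-1}\le\Lambda\le\delta^{-c},\qquad p,w\text{ are holomorphic with }|p|,|w|\le\Lambda\text{ for }|y-y_0|<\Lambda^{-1}.
\end{equation}
Put $b(y):=\sigma a\,(M\delta/B)\,w(y)$.

\begin{proposition}\label{prop:passage}
Assume \eqref{standing}, and let $L\in\mathbb C$ satisfy
\begin{equation}\label{L}
|\Im L|\le\frac\pi2,\qquad\Lambda^{-2}\le\delta|e^L|\le\Lambda^2,\qquad\dist\big(b(y_0)e^L,[-a,a]\big)\le\Lambda^{-1}.
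\end{equation}
Let $\mathcal R$ be the $\kappa$-neighborhood of the segment $[0,L]$. Then \eqref{section}, \eqref{KGD} has a holomorphic solution for $s\in\mathcal R$ and $|y-y_0|<\frac12\Lambda^{-5}$, and
\begin{equation}\label{twokinks}
u=K_\sigma(s)+k(b(y)e^s)+\bo(\delta\Lambda^C).
\end{equation}
If $y_0$, $L$ and the data are real, then any real $C^2$ solution having these section data for real $|y-y_0|<\Lambda^{-5}$ coincides with $u$ for real $s\in\mathcal R$ and real $|y-y_0|\le\Lambda^{-6}$.
\end{proposition}

\begin{proof}
Write $K=K_\sigma$ and $Z=b(y)e^s$. We first work on the larger set where $s$ is within $2\kappa$ of $[0,L]$ and $|y-y_0|<2\Lambda^{-5}$. There $s\in\mathcal S$, because $\Re L$ is large. Cauchy's estimate gives $|b(y)-b(y_0)||e^L|\le C/\Lambda$. Hence $|Z|\le C|e^{s-L}|$, and $Z$ lies within $C(\kappa+\Lambda^{-1}+1/\Re L)$ of $[-a,a]$. So $J:=k(Z)$ is holomorphic and solves $J_{ss}+V'(J)=0$, and
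\begin{equation}\label{sizes}
|K-K(\infty)|\le C|e^{-s}|,\qquad|J|\le C|Z|,\qquad|J-Z|\le C|Z|^2,\qquad|Z|\le C\delta\Lambda|e^s| .
\end{equation}
All arguments of $V$ below lie in a thin complex neighborhood of $[-3\omega,3\omega]$ on which $V$ is holomorphic.

\emph{The first correction.} Let $\varphi$ solve the ordinary differential equation
\[
\varphi_{ss}+V''(K)\varphi=\delta\mathcal DK=\delta(p^2K''+p'K')
\]
with the linearization of \eqref{section} as initial data:
\[
\varphi=0,\qquad\varphi_s=\delta\Big(\tfrac12p^2K'(0)+\frac{Mw-M_\sigma p'}{K'(0)}\Big)\qquad\text{at }s=0 .
\]
The operator $\partial_s^2+V''(K)$ annihilates $K'$ and maps $sK'$ to $2K''$. Therefore $\psi:=\varphi-\frac12\delta p^2sK'$ satisfies
\[
K'\psi_s-K''\psi=\delta\Big(Mw-p'\int_s^\infty K'(s')^2ds'\Big).
\]
For bounded $s$ we have $\varphi=\bo(\delta\Lambda^2)$. For $\Re s>s_0$ we have $K'=\frac{B}{2\sigma a}e^{-s}(1+\bo(e^{-s}))$, and integration of $(\psi/K')_s$ gives $\psi=Z+\bo(\delta\Lambda^2)$. Thus $r:=\varphi-Z=\bo(\delta\Lambda^2)$ throughout.

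\emph{The residual.} Let $\dot u:=K+J+r$. Since $r_{ss}=\delta\mathcal DK-V''(K)(r+Z)-Z$, we have
\begin{multline*}
\dot u_{ss}-\delta\mathcal D\dot u+V'(\dot u)=\big[V'(K+J+r)-V'(K+J)-V''(K)r\big]\\
+\Phi(K,J)+(V''(K)+1)(J-Z)-\delta\mathcal D(J+r),
\end{multline*}
where $\Phi(K,J):=V'(K+J)-V'(K)-V'(J)-(V''(K)+1)J$. The bracket is $\bo(|r|(|J|+|r|))$. The function $\Phi$ vanishes for $K=K(\infty)$ and vanishes to second order at $J=0$, so $|\Phi|\le C|e^{-s}||J|^2$. Also $|V''(K)+1|\le C|e^{-s}|$. By \eqref{sizes} and Cauchy's estimate, the residual is
\begin{equation}\label{residual}
\bo(\delta^2\Lambda^C|e^s|),\qquad s\in\mathcal R,\quad|y-y_0|<\Lambda^{-5}.
\end{equation}
The Cauchy data of $\dot u=K+\varphi+(J-Z)$ differ from \eqref{section} by $\bo(\delta^2\Lambda^C)$. We remove this discrepancy by adding to $\dot u$ a function that is affine in $s$. As $|s|\le C\Lambda$, the bound \eqref{residual} is preserved.

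\emph{The error.} Put $u=\dot u+v$ and $g:=-1-V''(\dot u)$. Then $|g|\le C(|e^{-s}|+|e^{s-L}|+\delta\Lambda^C)$, so Lemma~\ref{lem:linear} applies with $\rho=\Lambda^{-5}$, $d=C\Lambda$ and $A=C$. The function $v$ must solve the problem in that lemma, with $-f$ equal to the residual plus
\[
n(v):=V'(\dot u+v)-V'(\dot u)-V''(\dot u)v .
\]
Since $|e^s|\le C\Lambda^2/\delta$, we have $\|n(v)-n(\tilde v)\|\le C\Lambda^2\delta^{-1}(\|v\|+\|\tilde v\|)\|v-\tilde v\|$. If $c$ in \eqref{standing} is small, the contraction principle gives a solution with $\|v\|\le\delta^2\Lambda^C$. Hence $|v|\le\delta\Lambda^C$, which proves \eqref{twokinks}.

In the real case $u$ is real, and the curve $s=0$ is spacelike because $\sqrt\delta|p|\le\frac12$. The characteristics $y\pm\sqrt\delta\,T=\text{const}$ through a real point with $s\in\mathcal R$ reach this curve after moving at most $C\sqrt\delta\Lambda$ in $y$. The last assertion therefore follows from uniqueness in characteristic triangles.
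\end{proof}

By Cauchy's estimate, \eqref{twokinks} may be differentiated twice when $s$ is within $\kappa/2$ of $[0,L]$ and $|y-y_0|\le\Lambda^{-6}$.

\subsection{The return map}
\begin{proposition}\label{prop:return}
Assume \eqref{standing}. Suppose that $|w(y_0)|\ge\Lambda^{-1}$ and that $\Re(\iota w(y_0))>0$, where $\iota=\pm1$. Put $\tilde\sigma:=\sigma\iota\sgn B$. Then near $y_0$ the solution with section data $(\sigma,\tau,w)$ has a second set of section data $(\tilde\sigma,\tilde\tau,\tilde w)$. With $\tilde p=-\tilde\tau'$,
\begin{equation}\label{return}
\tilde\tau=\tau+\log\frac{|B|}{M\delta\iota w}+R_0,\qquad\tilde p=p+\frac{w'}{w}+R_1,\qquad\tilde w=w+\tilde p'+R_2,\qquad|R_j|\le\delta\Lambda^C .
\end{equation}
Moreover:
\begin{itemize}
\item[(a)] For fixed $\delta,\sigma,\iota$, the values $R_j(y_0)$ are determined by the germs $p(y_0+\cdot)$ and $w(y_0+\cdot)$. They are holomorphic in $y_0$ and in any parameters on which $p$ and $w$ depend holomorphically.
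\item[(b)] If $p$ and $w$ are constant, then $R_1=R_2=0$.
\item[(c)] In the real case, $\tilde\tau$ is the first exit time after $\tau$. For $y=y_0$ and $\tau\le T\le\tilde\tau$,
\[
u=K_\sigma(T-\tau)+K_{\tilde\sigma}(T-\tilde\tau)+\bo(\delta\Lambda^C),\qquad\Big|\frac{\en}{M\delta}-w\Big|\le|p'|+|\tilde p'|+\delta\Lambda^C .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $\ell(y)$ be the logarithm in \eqref{return}, with its principal value at $y_0$. Then $be^\ell=\tilde\sigma a$, so $L:=\ell(y_0)$ satisfies \eqref{L}. Also $\ell=L+\bo(\Lambda^{-2})$ for $|y-y_0|<\Lambda^{-5}$. Formula \eqref{twokinks} becomes
\begin{equation}\label{twokinks2}
u=K_\sigma(s)+K_{\tilde\sigma}(s-\ell(y))+\bo(\delta\Lambda^C).
\end{equation}
For $|s-\ell|\le\kappa/4$ the first term is $K_\sigma(\infty)+\bo(\delta\Lambda^C)$. By Rouch\'e's theorem, the equation $u-K_\sigma(\infty)=K_{\tilde\sigma}(0)$ has exactly one root $s=\ell+R_0$ in this disk. The function $R_0$ is holomorphic and is $\bo(\delta\Lambda^C)$. This defines $\tilde\tau$, and $R_1=-R_0'$. We define $\tilde w$ by \eqref{sectionenergy} on the new curve.

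For a single kink $K_\sigma(T-\tau(y))$, the expression $u_Tu_{yy}-u_yu_{Ty}$ equals $p'(K_\sigma')^2$. When \eqref{twokinks2} is inserted in this expression, the cross terms contain the factor $e^{-s}e^{s-L}=\bo(\delta\Lambda^2)$. So \eqref{energy} gives
\[
\delta^{-1}\en_T=p'K_\sigma'(s)^2+\tilde p'K_{\tilde\sigma}'(s-\ell)^2+\bo(\delta\Lambda^C).
\]
Integrating from $s=0$ to $s=\ell+R_0$, we obtain
\[
M\tilde w-M_{\tilde\sigma}\tilde p'=(Mw-M_\sigma p')+M_\sigma p'+(M-M_{\tilde\sigma})\tilde p'+\bo(\delta\Lambda^C),
\]
which is the bound for $R_2$. Stopping the integration earlier gives the energy bound in (c). The rest of (c) follows from \eqref{twokinks2} and its $s$-derivative.

The function $u$ is the analytic continuation along $[0,\ell(y)]$ of the unique holomorphic germ solving the Cauchy problem. It therefore does not depend on $\Lambda$ or on the base point. For nearby values of a parameter we may keep the same $L$, and every step in the construction is then a uniform limit of holomorphic functions. This proves (a).

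If $p$ and $w$ are constant, then $u$ is a function of $s$ alone. So $R_0$ is constant, and $\en_T=0$ by \eqref{energy}. This proves (b).
\end{proof}

\subsection{The first section}
We return to the solution of \eqref{KG}, with $\delta$ given by \eqref{scaling}.

\begin{lemma}\label{lem:first}
For small $\epsilon$ the solution has section data $(\sgn\zeta_*,\tau_0,w_1)$ that extend holomorphically to $|y|<c/\delta$. In this disk, with $p_0=-\tau_0'$,
\[
\tau_0=\log\frac a{|\zeta_*|}+\bo(\delta|y|+\delta^3),\qquad p_0=\bo(\delta),\qquad p_0'=\bo(\delta^2),\qquad w_1=-\frac y6+\bo(\delta|y|^2+\delta^2).
\]
\end{lemma}

\begin{proof}
Let $u^0(T,x)$ solve $u^0_{TT}+V'(u^0)=0$ with data $(F(x),G(x))$. It is holomorphic for $x$ in a fixed disk and $T$ in a thin convex neighborhood of $[\log(a/|\zeta_*|),0]$, and $u^0(T,0)=k(\zeta_*e^T)$. Its residual in the equation $u_{TT}-\epsilon^2u_{xx}+V'(u)=0$ is $\bo(\epsilon^2)$.

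Apply Lemma~\ref{lem:linear} with $(\epsilon^2,x,0)$ in place of $(\delta,y,p)$, and use the contraction and uniqueness arguments of Proposition~\ref{prop:passage}. On a smaller fixed disk this gives a holomorphic extension $u=u^0+\bo(\epsilon^2)$ of the solution. By Rouch\'e's theorem, $u=k(a\sgn\zeta_*)$ on a holomorphic curve $T=\log(a/|\zeta_*|)+\bo(|x|+\epsilon^2)$. On this curve $\en=\nu x+\bo(|x|^2+\epsilon^2)$. Now use \eqref{scaling} and \eqref{sectionenergy}.
\end{proof}

\section{Analysis near the crossing point}\label{sec:inner}
\subsection{Iteration of the return map}\label{sec:iteration}
Fix $n\ge1$ and $y_0\in\mathbb R\setminus\mathcal Z_n$, and suppose that
\begin{equation}\label{Lambda}
\Lambda\ge\max\big\{\log\epsilon^{-1},\ n,\ |y_0|,\ 1/\dist(y_0,\mathcal Z_n)\big\}.
\end{equation}
Let $|y-y_0|\le\Lambda^{-4}$ and $1\le m\le n$. The partial fraction expansion gives $|\pp_m|\le2\Lambda^3$ and $|\pp_m'|\le4\Lambda^4$. Then \eqref{Toda} and the second identity in \eqref{identities} give
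\begin{equation}\label{Wbounds}
|\pw_m|,\,|\pw_{m+1}|\le5\Lambda^5,\qquad|\pw_m|\ge\frac1{24\Lambda^3},\qquad\Big|\log\frac{\pw_m(y)}{\pw_m(y_0)}\Big|\le\frac4\Lambda .
\end{equation}

Let $D_m$ be the disk about $y_0$ of radius $\Lambda^{-4}-3m\Lambda^{-6}\ge\frac12\Lambda^{-4}$. We claim that there are constants $C_0<C_1$ such that the following holds if $\delta\Lambda^{C_1n}\le1$. For $0\le m\le n$ the solution has section data $(\sigma_m,\tau_m,w_{m+1})$ on $D_m\cap\mathbb R$. These extend holomorphically to $D_m$, and with $p_m=-\tau_m'$,
\begin{equation}\label{dm}
d_m:=\sup_{D_m}\big(|p_m-\pp_m|+|w_{m+1}-\pw_{m+1}|\big)\le\delta\Lambda^{C_0(m+1)} .
\end{equation}

For $m=0$ this is Lemma~\ref{lem:first}. Suppose that it holds for $m-1$. If $C_1$ is large compared with $C_0$, then $d_{m-1}\le\Lambda^{-6}$ and $\Lambda^6\le\delta^{-c}$. By \eqref{Wbounds}, Proposition~\ref{prop:return} then applies, with $\Lambda^6$ in place of $\Lambda$ and $\iota=\sgn\pw_m(y_0)$, at every point of $D_{m-1}$ at distance more than $\Lambda^{-6}$ from the boundary. By part (a) of that proposition the resulting germs fit together. By the last assertion of Proposition~\ref{prop:passage}, on the real axis they are section data of the true solution. Now subtract \eqref{Toda} from \eqref{return}, and use Cauchy's estimate twice, each time with a loss $\Lambda^{-6}$ of radius. This gives $d_m\le\Lambda^C(d_{m-1}+\delta)$ with $C$ independent of $C_0$. The claim follows if $C_0>C$.

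\subsection{Asymptotic formulae for the grid of kinks}
\begin{theorem}[Universality of the rational Painlev\'e-II functions]\label{thm:inner}
Let $V$, $F$ and $G$ be as in \S\ref{sec:results}, and recall \eqref{scaling}--\eqref{Tm}. There is a constant $C_1$ such that the following holds for all small $\epsilon$. Let $n\ge1$, $y_0\in\mathbb R$ and $\Lambda$ satisfy \eqref{Lambda}, and suppose that $\Theta:=\delta\Lambda^{C_1n}\le1$. Then the exit times $\tau_0,\dots,\tau_n$ exist and are analytic near $y_0$. At $y=y_0$,
\begin{equation}\label{innerkinks}
\tau_m=T_m+\log a+\bo(\Theta),\qquad\tau_m'=-\pp_m+\bo(\Theta),\qquad0\le m\le n,
\end{equation}
and
\begin{equation}\label{innersum}
u=\sum_{m=0}^nk\Big(\zeta_*\Big(\frac{M\delta}B\Big)^m\pu_m(y)\,e^T\Big)+\bo(\Theta),\qquad0\le T\le T_n(y).
\end{equation}
In particular, if $n\le c\log\epsilon^{-1}/\log\log\epsilon^{-1}$, these formulae hold with error $\bo(\epsilon^{1/2})$ for all real $|y|\le(\log\epsilon^{-1})^4$ outside a set of measure at most $2/\log\epsilon^{-1}$.

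If $F$ and $G$ are only $C^\infty$ near $0$, then \eqref{innersum} still holds for each fixed $n$, uniformly on compact subsets of $\mathbb R\setminus\mathcal Z_n$, with error $\bo(\epsilon^{2/3}(\log\epsilon^{-1})^{C(n)})$.
\end{theorem}

\begin{proof}
The formula for $\tau_m'$ is contained in \eqref{dm}. Put $\hat\zeta_m:=\sigma_mae^{T-\tau_m}$. By \eqref{return},
\begin{equation}\label{ratio}
\hat\zeta_m/\hat\zeta_{m-1}=(M\delta/B)\,w_m\,(1+\bo(\delta\Lambda^C)).
\end{equation}
With Lemma~\ref{lem:first}, \eqref{Wbounds} and \eqref{dm}, this gives $\hat\zeta_m/\zeta_m=\exp\bo(\Theta)$ when $C_1$ is large. This proves \eqref{innerkinks}.

For $\tau_{m-1}\le T\le\tau_m$, Proposition~\ref{prop:return}(c) gives
\[
u=\sum_{j<m-1}k(\sigma_j\infty)+k(\hat\zeta_{m-1})+k(\hat\zeta_m)+\bo(\delta\Lambda^C).
\]
The ratios \eqref{ratio} are $\bo(\delta\Lambda^5)$. Hence the terms $k(\hat\zeta_j)-k(\sigma_j\infty)$ with $j<m-1$ and the terms $k(\hat\zeta_j)$ with $j>m$ add up to $\bo(\delta\Lambda^5)$, and
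\begin{equation}\label{hatsum}
u=\sum_{j=0}^nk(\hat\zeta_j)+\bo(\delta\Lambda^C).
\end{equation}
The remaining interval from $\tau_n$ to $T_n$ has bounded length. There \eqref{hatsum} follows from Proposition~\ref{prop:passage}, with $\Lambda^6$ in place of $\Lambda$ and $\delta e^L=\Lambda^{-12}$. Since $\zeta k'(\zeta)$ is bounded on $\mathbb R$, we may replace $\hat\zeta_j$ by $\zeta_j$. This gives \eqref{innersum}, after an increase of $C_1$ to absorb the number of terms.

For the next assertion take $\Lambda=(\log\epsilon^{-1})^4$, and recall that $\mathcal Z_n$ has at most $n^3$ points.

If the data are $C^\infty$, replace them by their Taylor polynomials of degree $q\ge1$ at $0$, and apply what has been proved. The relevant backward light cones lie below the graph of $T_n$, and their bases lie in $|x|=\bo(\delta)$. There the data have changed by $\bo(\delta^{q+1})$. By d'Alembert's formula and Gronwall's inequality, the solution changes by $\bo(\delta^{q+1}e^{CT})$, with $C$ depending only on $V$. As $T\le n\log\delta^{-1}+\bo(1)$, this is $\bo(\delta)$ when $q$ is large.
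\end{proof}

By \eqref{innerkinks}, the large-degree formulae of \cite{BM14,BM15} for $\pp_m$ on the real axis describe the slopes of the kinks of \eqref{KG} in the stated range of $m$ and $y$.

\subsection{Grazing collisions}
The profile of a collision is supplied by the next lemma, which is proved in \S\ref{app:W}.

\begin{lemma}\label{lem:W}
The equation $W_{SS}-W_{XX}+V'(W)=0$ has a unique solution on $\mathbb R^2$ such that $W-Xe^S$ and its $S$-derivative are $\bo(e^{3S/2})$ as $S\to-\infty$ in each cone $|X|\le R-S$.
\end{lemma}

For sine-Gordon, $W=4\arctan(X\operatorname{sech}(S-\log8))$. This is the double soliton that models the grazing collisions in \cite{BM12}.

\begin{theorem}[Universality of the collisions]\label{thm:collision}
Fix $m\ge1$ and a real zero $y_0\notin\mathcal Z_{m-1}$ of $\pu_m$. Define $X=\pm(y-y_0)/\sqrt\delta$ and $S=T-\mathrm{const}$ by requiring that
\[
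\zeta_*(M\delta/B)^m\,\pu_m'(y_0)(y-y_0)\,e^T=Xe^S .
\]
Then, uniformly for bounded $(X,S)$,
\[
u=W(X,S)+\bo\big(\epsilon^{1/3}(\log\epsilon^{-1})^{C}\big),
\]
modulo $\omega$ in case \emph{(P)}. The constants may depend on $m$ and on the bounded set.
\end{theorem}

\begin{proof}
Work in a cone $|X|\le R-S$, and let $|v|(S)$ denote the supremum of $|v|$ on the cross-section at time $S$. The retarded fundamental solution of $\partial_S^2-\partial_X^2-1$ is $\frac12I_0(\sqrt{S^2-X^2})$ on $|X|<S$, where $I_0$ is the modified Bessel function. It and its $S$-derivative are positive measures in $X$, of masses $\sinh S$ and $\cosh S$. So $v_{SS}-v_{XX}-v=f$ implies
\begin{equation}\label{Duhamel}
|v|(S)\le e^{S-S_1}(|v|+|v_S|)(S_1)+\int_{S_1}^Se^{S-S'}|f|(S')\,dS' .
\end{equation}

Let $\Lambda=\log\epsilon^{-1}$. By \S\ref{sec:iteration} with $n=m-1$, or by Lemma~\ref{lem:first} if $m=1$, there are section data $(\sigma_{m-1},\tau_{m-1},w_m)$ near $y_0$ with $w_m=\pw_m+\bo(\delta\Lambda^C)$. Since $\pw_m(y_0)=0$, Proposition~\ref{prop:passage} applies with $\Lambda^6$ in place of $\Lambda$ and $L=\log\delta^{-1}$.

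Let $S_1$ correspond to $T=\tau_{m-1}(y_0)+L$. The zero $y_0$ is simple, so $e^{S_1}$ is comparable to $\sqrt\delta$. On the cross-section at $S_1$ we have $|y-y_0|\le C\sqrt\delta\Lambda$ and $\delta\hat\zeta_{m-1}=\bo(1)$. Therefore
\[
be^s=(M\delta/B)\,w_m\hat\zeta_{m-1}=\zeta_m+\bo(\delta\Lambda^C)=Xe^{S_1}+\bo(\delta\Lambda^C).
\]
Put $v:=u-\sum_{j<m}k(\sigma_j\infty)-W$. By \eqref{twokinks} and \eqref{Wsharp}, both $v$ and $v_S$ are $\bo(\delta\Lambda^C)$ at $S_1$.

As long as $|v|\le\delta^{1/4}$, we may apply \eqref{Duhamel} with $|f|\le C(|W|+\delta^{1/4})|v|$. The integral of $|W|(S)+\delta^{1/4}$ over $[S_1,R]$ is bounded. Gronwall's inequality gives $|v|(S)\le\delta\Lambda^Ce^{S-S_1}\le\sqrt\delta\Lambda^C$. Thus the condition $|v|\le\delta^{1/4}$ persists up to $S=R$, and the theorem follows.
\end{proof}

\section{Analysis for times independent of $\epsilon$}\label{sec:outer}
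The iteration in \S\ref{sec:iteration} loses a factor $\Lambda^C$ at each step. To take of the order of $\epsilon^{-1}$ steps, we need norms in which almost nothing is lost.

\subsection{Rescaling}
Fix a small $x\neq0$ and let $y_0$ be the corresponding value of $y$. Let $0<\eta\le\frac12$ and $n\ge1$ satisfy
\begin{equation}\label{outerrange}
y_c\,(n+2)^{2/3}\le(1-\eta)|y_0| .
\end{equation}
Put
\begin{equation}\label{N}
N:=\frac{|y_0|^{3/2}}{\sqrt6}=\Big(\frac{|\nu|}{M}\Big)^{1/2}\frac{|x|^{3/2}}{\epsilon},\qquad\lambda:=-\frac{y_0}N,\qquad\iota:=-\sgn y_0=\sgn(\nu x).
\end{equation}
We use the coordinate $\xi$ defined by $y=y_0+\lambda\xi$, and we replace $(\delta,p,w)$ by $(\delta/\lambda^2,\lambda p,\lambda^2w)$. This preserves the form of \eqref{KGs}, of \eqref{section}, and of the recursion in \eqref{Toda}. The new small parameter is
\[
\delta_1:=\delta/\lambda^2=|\nu x|/M .
\]
Through the end of \S\ref{sec:error}, the symbols $p_m,w_m,\pp_m,\pw_m$ denote the rescaled functions of $\xi$. Thus $\pp_0=0$ and $\pw_1=\iota(1-\xi/N)$. Condition \eqref{outerrange} becomes
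\[
n+2\le N\vartheta_*,\qquad\vartheta_*:=8\alpha_0^3<1,\qquad\alpha_0:=\sqrt{(1-\eta)/6}.
\]

For a germ $f=\sum f_j\xi^j$ let $\|f\|_r:=\sum|f_j|r^j$. This norm is submultiplicative, and $\|f'\|_r=\partial_r\|f\|_r$ is a convex function of $r\geq0$. Hence
\begin{equation}\label{midpoint}
\|f\|_{r-h/2}+h\|f'\|_r\le\|f\|_{r+h/2},\qquad0\le h\le2r .
\end{equation}

\subsection{Majorants for the rational functions}
Define $\alpha(\vartheta)\in[\alpha_0,2\alpha_0]$ and $z(\vartheta)$ for $0\le\vartheta\le\vartheta_*$ by
\begin{equation}\label{characteristic}
\vartheta=2\alpha^2(\alpha-\alpha_0),\qquad z=1-\alpha^2-2(\alpha-\alpha_0)^2 .
\end{equation}
Then $\alpha$ is increasing, $z'(\vartheta)=-1/\alpha$, and $z(\vartheta_*)=\eta$. This curve is a characteristic of the continuum limit of \eqref{Toda}, and it dictates how fast our disks must shrink. For $1\le m\le n+2$ put
\[
\vartheta_m:=\frac{m-\frac12}N,\qquad c_m:=\frac1{\alpha(\vartheta_m)}\in[1,4],\qquad\beta_m:=\min\Big\{\frac1{N\eta},\frac1{N(\vartheta_*-\vartheta_m)}\Big\}.
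\]
We have $\beta_m\le1$ for $m\le n+1$. Comparison with the harmonic series gives
\begin{equation}\label{betasum}
\sum_{m=1}^n\beta_m\le C\log\eta^{-1}.
\end{equation}

\begin{lemma}\label{lem:majorant}
For $1\le m\le n+1$ and $0\le r\le N(z(\vartheta_m)-\eta/4)$,
\[
\|\pw_m-\iota\|_r\le\tfrac{11}{12},\qquad\|1/\pw_m\|_r\le c_m^2,\qquad\|\pp_{m-1}\|_r\le1,\qquad\|\pw_m'\|_r+\|\pp_{m-1}'\|_r\le C\beta_m .
\]
Moreover $\iota\pw_m(0)\ge\frac23$.
\end{lemma}
The proof is in \S\ref{app:majorant}.

\subsection{Error analysis}\label{sec:error}
Let $\gamma:=\gamma_0\eta$, where $\gamma_0\le1/256$ is a small constant. We use Proposition~\ref{prop:return} with $\delta_1$ in place of $\delta$ and with $\Lambda:=(2/\gamma)\log\delta_1^{-1}$. Let $\theta:=\delta_1\Lambda^C$ be the resulting bound in \eqref{return}. We assume that
\begin{equation}\label{Theta}
\Theta:=|x|\big(\eta^{-1}\log|x|^{-1}\big)^{C_2}\le1
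\end{equation}
for a sufficiently large constant $C_2$. This ensures that $\Lambda\le\delta_1^{-c}$, and that $\theta\eta^{-C}$ is as small as required for the finitely many constants $C$ that occur below. Define the seminorm
\[
\Delta_r(f):=\|f\|_{r+\gamma}-\|f\|_r=\sum_{j\ge1}\frac{\gamma^j}{j!}\|f^{(j)}\|_r ,
\]
which increases with $r$. The remainders in \eqref{return} vanish on constant data, and so they can be bounded by this seminorm. The precise statement, proved in \S\ref{app:remainder}, is as follows.

\begin{lemma}\label{lem:remainder}
Suppose that $r>0$, $\|p\|_r\le2$, $\|w-\iota\|_r\le0.95$ and $\Delta:=\Delta_r(p)+\Delta_r(w)\le1/200$. Then Proposition~\ref{prop:return} applies at every point of $|\xi|<r$, and $\|R_1\|_r+\|R_2\|_r\le C\theta\Delta$.
\end{lemma}

Define radii by
\[
h_m:=c_m+\gamma,\qquad r_1:=N(z(\vartheta_1)-\eta/2),\qquad r_{m+1}:=r_m-h_m-\gamma .
\]
Since $1/\alpha$ decreases, $c_{m+1}\le N(z(\vartheta_m)-z(\vartheta_{m+1}))\le c_m$. The upper bound gives $r_m+\gamma\le N(z(\vartheta_m)-\eta/4)$, so Lemma~\ref{lem:majorant} is available at radius $r_m+\gamma$. The lower bound, together with $c_1\le c_{n+1}+c_{n+2}$, gives $\sum_{m\le n}c_m\le N(z(\vartheta_1)-\eta)$. Hence $r_{n+1}\ge N\eta/2-2\gamma n>0$.

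Let $\Pi_m:=p_m-\pp_m$ and $\Xi_m:=w_m-\pw_m$. We measure these two errors on staggered disks:
\[
\mathcal N_m:=\|\Pi_{m-1}\|_{r_m+\gamma}+h_m\|\Xi_m\|_{r_m+\gamma+h_m/2}.
\]
For $m=1$ both radii are at most $2N$. Lemma~\ref{lem:first} bounds $\Pi_0$ and $\Xi_1$ by $C\delta_1$ on $|\xi|\le4N$, so $\mathcal N_1\le C\delta_1$.

Suppose, for some $m\le n$, that the solution has section data $(\sigma_{m-1},\tau_{m-1},w_m)$ for real $|\xi|<r_m+\gamma$, and that $\mathcal N_m\le\gamma_0\gamma$. Write $r=r_m$ and $h=h_m$. By Lemma~\ref{lem:majorant},
\begin{equation}\label{Delta}
\Delta:=\Delta_r(p_{m-1})+\Delta_r(w_m)\le\Delta_r(\Pi_{m-1})+\Delta_{r+h/2}(\Xi_m)+C\gamma\beta_m .
\end{equation}
If $\gamma_0$ is small, the hypotheses of Lemma~\ref{lem:remainder} hold, and
\[
\|1/w_m\|_r\le\frac{c_m^2}{1-16\,\mathcal N_m}\le h^2 .
\]
As in \S\ref{sec:iteration}, the next section data exist on $|\xi|<r$, and on the real diameter they belong to the true solution. Subtraction of \eqref{Toda} from \eqref{return} gives
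\[
\Pi_m=\Pi_{m-1}+\frac{\Xi_m'}{w_m}-\frac{\Xi_m\pw_m'}{w_m\pw_m}+R_1,\qquad\Xi_{m+1}=\Xi_m+\Pi_m'+R_2 .
\]
We now use $h_{m+1}\le h$ and apply \eqref{midpoint} twice:
\begin{align*}
\mathcal N_{m+1}&\le\|\Pi_m\|_{r-h}+h\|\Pi_m'\|_{r-h/2}+h\|\Xi_m\|_{r-h/2}+h\|R_2\|_r\\
&\le\|\Pi_m\|_r+h\|\Xi_m\|_{r-h/2}+C\theta\Delta\\
&\le\|\Pi_{m-1}\|_r+h^2\|\Xi_m'\|_r+h\|\Xi_m\|_{r-h/2}+C\beta_m\mathcal N_m+C\theta\Delta\\
&\le\|\Pi_{m-1}\|_r+h\|\Xi_m\|_{r+h/2}+C\beta_m\mathcal N_m+C\theta\Delta .
\end{align*}
The first two terms of the last line add up to $\mathcal N_m-\Delta_r(\Pi_{m-1})-h\Delta_{r+h/2}(\Xi_m)$. Since $C\theta\le1\le h$, the two negative terms absorb the contribution of the first two terms in \eqref{Delta}. Therefore
\[
\mathcal N_{m+1}+\theta\le(1+C\beta_m)(\mathcal N_m+\theta).
\]
By \eqref{betasum}, it follows that $\mathcal N_{m+1}\le\theta\eta^{-C}$. This is at most $\gamma_0\gamma$ by \eqref{Theta}, so the induction continues. We have proved that
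\begin{equation}\label{Nbound}
\mathcal N_m\le\theta\eta^{-C}\le\Theta,\qquad1\le m\le n+1 .
\end{equation}

\subsection{Asymptotic formulae up to the cusp}
We state the results in the original variable $y$.

\begin{theorem}[Matching to times independent of $\epsilon$]\label{thm:outer}
Let $V$, $F$ and $G$ be as in \S\ref{sec:results}. There are constants $x_1>0$ and $C_2$, independent of $\epsilon$, with the following property. Let $0<|x|\le x_1$, $0<\eta\le\frac12$ and $n\ge1$ satisfy
\[
y_c\,(n+2)^{2/3}\le(1-\eta)|y|,\qquad\Theta:=|x|\big(\eta^{-1}\log|x|^{-1}\big)^{C_2}\le1,
\]
where $y$ is given by \eqref{scaling}. Then the exit times $\tau_0,\dots,\tau_n$ exist and are analytic near $y$. For $1\le m\le n$,
\begin{equation}\label{outerkinks}
\tau_m-\tau_{m-1}=\log\left|\frac{B\,\pu_{m-1}(y)}{M\delta\,\pu_m(y)}\right|+\bo(\Theta),\qquad\tau_m'(y)=-\pp_m(y)+\bo(|y|^{1/2}\Theta),
\end{equation}
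and
\begin{equation}\label{outersum}
u=\sum_{m=0}^nk\big(\sgn(\zeta_m)\,a\,e^{T-\tau_m}\big)+\bo(\Theta),\qquad0\le T\le\tau_n .
\end{equation}
\end{theorem}

\begin{proof}
Evaluate \eqref{Nbound} at $\xi=0$, and use \eqref{return} and the bound $|\pw_m(0)|\ge\frac23$. Undoing the rescaling gives \eqref{outerkinks}. Formula \eqref{outersum} is obtained in the same way as \eqref{hatsum}. The ratios \eqref{ratio} are now $\bo(\delta_1)$, so the distant terms form geometric series and the error does not grow with $n$.
\end{proof}

For fixed $x$, the number of kinks covered is of order $\epsilon^{-1}$ by \eqref{N}. We can therefore let $\epsilon\downarrow0$ at a fixed point $(x,t)$.

\begin{corollary}[Universal modulation outside the cusp]\label{cor:cubic}
For $0\le\varrho<1$, let $H_\pm(\varrho)$ be the unique root $H>\frac23$ of
\[
H^2(1-H)=\pm\tfrac4{27}\varrho^2 .
\]
Recall \eqref{tb} and \eqref{energy}. For every $\varrho_0<1$,
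\[
\lim_{x\to0}\ \limsup_{\epsilon\downarrow0}\ \sup_{0\le t\le\varrho_0t_b(x)}\left|\frac{\en(x,t)}{\nu x}-H_{\sgn(\nu x)}\Big(\frac t{t_b(x)}\Big)\right|=0 .
\]
\end{corollary}

\begin{proof}
Fix $\eta$ with $(1-\eta)^{3/2}>\varrho_0$, take $n$ maximal, and use the rescaled functions at $\xi=0$. By Lemma~\ref{lem:majorant} and \eqref{Toda}, consecutive $\pp_m$ differ by $\bo(1/(N\eta))$, and so do consecutive $\pw_m$. The rescaled identities \eqref{identities} have right sides $2\iota$ and $-\iota(2m-1)/N$. Eliminating $\pp_m$, we find that $H=\iota\pw_m\ge\frac23$ satisfies
\[
H^2(1-H)=\tfrac12\iota\,(m/N)^2+\bo(1/(N\eta)).
\]
The left side is strictly decreasing for $H\ge\frac23$, so it has a continuous inverse there.

Let $\tau_{m-1}\le T\le\tau_m$. By \eqref{return} and \eqref{Nbound}, $p_m'=w_{m+1}-w_m+\bo(\theta)=\bo(\Theta+1/(N\eta))$. The same bound holds for $p_{m-1}'$, by Lemma~\ref{lem:first} if $m=1$. Since $\nu x=\iota M\delta_1$, Proposition~\ref{prop:return}(c) gives $\en/(\nu x)=H+\bo(\Theta+1/(N\eta))$.

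Finally, each difference $\tau_j-\tau_{j-1}$ equals $\log|x|^{-1}+\bo(1)$. By \eqref{N},
\[
t/t_b(x)=(3/2)^{3/2}\,m/N+\bo\big(1/N+1/\log|x|^{-1}\big).
\]
In particular $\epsilon\tau_n>\varrho_0t_b(x)$ when $x$ and $1/N$ are small. Let $\epsilon\downarrow0$, so that $N\to\infty$, and then let $x\to0$.
\end{proof}

The profile $H_+$ has a square-root singularity at $\varrho=1$. This is the corner of the triangle, and Painlev\'e-I resolves it. Let $Y$ be the real tritronqu\'ee solution of $Y''=6Y^2+q$, characterized by $Y(q)\sim-(-q/6)^{1/2}$ as $q\to\infty$ with $|\arg(-q)|<4\pi/5$. It has no poles for $q\le0$ \cite{CHT}. Put
\[
y_m(q):=(m-\tfrac12)^{2/3}\big(-y_c+2^{-1/15}3^{1/3}m^{-4/5}q\big).
\]
By \cite[Theorem 3]{BM15}, uniformly on compact sets that contain no pole of $Y$,
\begin{equation}\label{corner}
m^{-1/3}\pp_m(y_m(q))=-6^{-1/3}-2^{7/15}3^{-1/3}m^{-2/5}Y(q)+\bo(m^{-3/5}),\qquad m\to\infty .
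\end{equation}

\begin{corollary}[The tritronqu\'ee solution at the cusp]\label{cor:PI}
Let $\mathcal K\subset\mathbb R$ be a compact set containing no pole of $Y$. For $\epsilon$ small and $m$ large, with constants depending on $\mathcal K$, the slope of the $m$th kink satisfies
\[
m^{-1/3}\tau_m'(y_m(q))=6^{-1/3}+2^{7/15}3^{-1/3}m^{-2/5}Y(q)+\bo(m^{-3/5})
\]
in each of the following cases:
\begin{itemize}
\item[(i)] $m\le\epsilon^{-c}$, $\mathcal K\subset(-\infty,0)$, and $q\in\mathcal K$;
\item[(ii)] $m\le c\log\epsilon^{-1}/\log\log\epsilon^{-1}$, and $q\in\mathcal K$ lies outside a set whose measure tends to zero with $\epsilon$.
\end{itemize}
\end{corollary}

\begin{proof}
In case (i), Theorem~\ref{thm:outer} applies with $n=m$ and with $\eta$ comparable to $m^{-4/5}$. Here $|x|$ is comparable to $(\epsilon m)^{2/3}$, so $\Theta\le1/m$ if $c$ is small. In case (ii), use Theorem~\ref{thm:inner}; the exceptional set of $q$ has measure $\bo(m^{2/15}/\log\epsilon^{-1})$. In both cases the formula follows from \eqref{corner}.
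\end{proof}

\appendix
\section{Proofs of Key Lemmas}
\subsection{Proof of Lemma~\ref{lem:linear}}\label{app:linear}
We use Ovsyannikov's method \cite{Ovs}. For $\mathbf v=(v_1,v_2,v_3):=(v,v_s,\sqrt\delta\,v_y)$ the equation becomes
\[
\partial_sv_1=v_2,\qquad(1-\delta p^2)\partial_sv_2=(1+g)v_1+\delta p'v_2+2\delta p\,\partial_yv_2+\sqrt\delta\,\partial_yv_3+f,\qquad\partial_sv_3=\sqrt\delta\,\partial_yv_2 .
\]
Conversely, a solution of this system with zero data satisfies $v_3=\sqrt\delta\,\partial_yv_1$. Write the system as $\mathbf v_s=\mathbf A\mathbf v+\sqrt\delta\,\mathbf A_1\mathbf v_y+\mathbf f$. In the Euclidean norm,
\[
|\mathbf A|\le1+C(\hat g+1/d),\qquad|\mathbf A_1|\le C,\qquad|\mathbf f|\le2|f|,
\]
with absolute constants. The propagator $\Psi(s,s';y)$ of $\mathbf v_s=\mathbf A\mathbf v$ is holomorphic for $y\in D$. It is bounded by the exponential of the integral of $1+C(\hat g+1/d)$ along $[s',s]$. These bounds multiply along a subdivision of $[s',s]\subset[0,s]$, and we need their product to be at most $C(A)|e^{s-s'}|$.

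To obtain this, we treat the leading part exactly. We have $\mathbf A=\mathbf A_0+\bo(\hat g+1/d)$, where $\mathbf A_0\mathbf v=(v_2,v_1,0)$. The matrix $\mathbf A_0$ is real symmetric with eigenvalues $0,\pm1$, so $|e^{s\mathbf A_0}|=e^{|\Re s|}$. Gronwall's inequality then gives the sharper bound
\begin{equation}\label{Psi}
|\Psi(s,s';y)|\le\exp\Big(|\Re(s-s')|+C\int_{[s',s]}(\hat g+1/d)\,|ds''|\Big).
\end{equation}
This bound is also multiplicative along a segment, and it is at most $C(A)|e^{s-s'}|$ for $s'\in[0,s]$.

Let $\mathcal G\mathbf f:=\int_0^s\Psi(s,s';y)\mathbf f(s',y)\,ds'$, and consider
\[
\mathbf v:=\sum_{j\ge0}\big(\sqrt\delta\,\mathcal G\mathbf A_1\partial_y\big)^j\mathcal G\mathbf f .
\]
Each term is holomorphic on $\Omega$. At a point $(s,y)\in\Omega$, the $j$th term is an integral over a source point $s'\in[0,s]$ and $j$ ordered points of $[s',s]$. These $j$ points fill a simplex of volume $|s-s'|^j/j!$. The function $\mathbf f(s',\cdot)$ and all coefficients are holomorphic on the disk about $y$ of radius $\delta^{1/4}|s-s'|$. We spend one $j$th of this radius on each derivative. By \eqref{Psi}, the $j$th term is bounded by
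\[
C(A)\int_{[0,s]}|e^{s-s'}|\,\frac{|s-s'|^j}{j!}\Big(\frac{C\sqrt\delta\,j}{\delta^{1/4}|s-s'|}\Big)^j|e^{s'}|\,\|f\|\,|ds'|\le C(A)\,d\,(Ce\delta^{1/4})^j|e^s|\,\|f\| .
\]
For small $\delta$ the series converges and solves the problem. Uniqueness holds because $s=0$ is non-characteristic. \qed

\subsection{Proof of Lemma~\ref{lem:W}}\label{app:W}
Let $\Gamma$ denote convolution with the retarded fundamental solution used in \eqref{Duhamel}. We solve
\[
W=Xe^S-\Gamma\big(V'(W)+W\big)
\]
on the part $S\le S_R$ of the cone $|X|\le R-S$. For small $W$ we have $|V'(W)+W|\le CW^2$ and $|V''(W)+1|\le C|W|$. The operator $\Gamma$ is bounded in the norm $\sup e^{-3S/2}|\cdot|$. If $-S_R$ is large, the right side is therefore a contraction on the unit ball about $Xe^S$ in this norm. The same estimates applied to the differentiated equation show that the fixed point is smooth. Inserting it in the right side gives
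\begin{equation}\label{Wsharp}
|W-Xe^S|+|W_S-Xe^S|\le C_R(1+S^2)e^{2S}.
\end{equation}
The solution extends to the whole cone by global existence for the Cauchy problem.

For uniqueness, apply \eqref{Duhamel} and Gronwall's inequality to the difference of two solutions, and let $S_1\to-\infty$. Uniqueness also shows that the solutions in different cones agree. \qed

\subsection{Proof of Lemma~\ref{lem:majorant}}\label{app:majorant}
Let $\sP(\vartheta,z)$ and $\sQ(\vartheta,z)$ be the formal power series without constant term that solve
\begin{equation}\label{PQ}
\sP=z+\tfrac12\sQ^2,\qquad\sQ=\frac{\vartheta}{1-\sP}.
\end{equation}
They are the limits of the increasing iteration of \eqref{PQ} started from zero, so their coefficients are non-negative. If \eqref{PQ} has a non-negative numerical solution with $\sP<1$ at a point $\vartheta,z\ge0$, then the series converge there and are bounded by that solution. Differentiation gives
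\begin{equation}\label{PQpde}
\sP_z=\Big(1-\frac{\sQ^2}{1-\sP}\Big)^{-1},\qquad\sP_\vartheta=\sQ_z=\frac{\sQ\,\sP_z}{1-\sP},\qquad\sQ_\vartheta=\frac{\sP_z}{1-\sP}.
\end{equation}

On the curve \eqref{characteristic}, the pair $(1-\alpha^2,2(\alpha-\alpha_0))$ solves \eqref{PQ}. Hence, for $0\le z\le z(\vartheta)$,
\[
\sP\le1-\alpha^2\le\tfrac{11}{12},\qquad\sQ\le2(\alpha-\alpha_0)<1,\qquad\sP_z\le\frac{\alpha^2}{(2\alpha_0-\alpha)(3\alpha-2\alpha_0)}\le\frac C{\vartheta_*-\vartheta},\qquad\sQ_z\le12\,\sP_z .
\]
For $z\le z(\vartheta)-\eta/4$, convexity in $z$ also gives $\sP_z\le4/\eta$. At the point $(\vartheta,z)=((2/3)^{3/2},0)$ there is a solution with $\sP=\frac13$. So $\sP(\vartheta,0)\le\frac13$ for $\vartheta\le\vartheta_*$.

In view of these bounds it is enough to prove that, as series in $\xi$,
\begin{equation}\label{majorize}
1-\iota\pw_m\ll\sP\Big(\vartheta_m,\frac\xi N\Big),\qquad\pp_{m-1}\ll\sQ\Big(\frac{m-1}N,\frac\xi N\Big).
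\end{equation}
This is clear for $m=1$. Assume it for some $m\le n$, and suppress the second argument. The coefficient of each power of $z$ in $\sP$ and $\sQ$ is a series in $\vartheta$ with non-negative coefficients, so \eqref{midpoint} applies to it in the variable $\vartheta$. By \eqref{Toda} and \eqref{PQpde},
\[
\pp_m\ll\sQ\Big(\frac{m-1}N\Big)+\frac1N\sQ_\vartheta(\vartheta_m)\ll\sQ\Big(\frac mN\Big),\qquad
1-\iota\pw_{m+1}\ll\sP(\vartheta_m)+\frac1N\sP_\vartheta\Big(\frac mN\Big)\ll\sP(\vartheta_{m+1}).
\]
This proves \eqref{majorize}. \qed

\subsection{Proof of Lemma~\ref{lem:remainder}}\label{app:remainder}
Any data with $|p|\le4$ and $|w-\iota|\le0.99$ on a disk of radius $\gamma/2$ satisfy the hypotheses of Proposition~\ref{prop:return} at the center of the disk. This proves the first assertion.

Fix $i\in\{1,2\}$ and an integer $l\ge1$. Let $\mathcal F_l(a_0,\dots,a_l,b_0,\dots,b_l)$ be the value of $R_i$ at the origin for the polynomial data
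\[
\sum_{j\le l}a_j(2\xi/\gamma)^j,\qquad\iota+\sum_{j\le l}b_j(2\xi/\gamma)^j .
\]
By Proposition~\ref{prop:return}(a), $\mathcal F_l$ is holomorphic and bounded by $\theta$ on the polydisk
\[
|a_0|<3,\qquad|b_0|<0.98,\qquad|a_j|,|b_j|<2^{-j}/100\quad(1\le j\le l).
\]
By Proposition~\ref{prop:return}(b), every monomial in its Taylor series contains a variable with $j\ge1$.

Now substitute the functions
\[
a_j=(\gamma/2)^j\,p^{(j)}(\xi)/j!,\qquad b_j=(\gamma/2)^j\,(w-\iota)^{(j)}(\xi)/j! .
\]
For $j\ge1$, the ratios of their norms $\|\cdot\|_r$ to the radii of the polydisk have sum at most $100\Delta\le\frac12$. Cauchy's inequalities and submultiplicativity give
\[
\|\mathcal F_l\|_r\le\theta\Big(1-\frac23\Big)^{-1}\Big(1-\frac{95}{98}\Big)^{-1}\Big(\frac1{1-100\Delta}-1\Big)\le C\theta\Delta,
\]
uniformly in $l$.

The value of this composite function at $\xi$ is the remainder computed from the Taylor polynomials of $p$ and $w$ at $\xi$. On the disk of radius $\gamma/2$ about $\xi$, the omitted tails are bounded by $2^{-l}\Delta$. They may therefore be multiplied by any complex number of modulus less than $2^l$ without violating the hypotheses of Proposition~\ref{prop:return}. Schwarz's lemma gives $|\mathcal F_l-R_i|\le2^{1-l}\theta$ on $|\xi|<r$. Thus the Taylor coefficients of $\mathcal F_l$ converge to those of $R_i$, and Fatou's lemma gives $\|R_i\|_r\le C\theta\Delta$. \qed

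\begin{thebibliography}{99}
\bibitem{BM12} R. J. Buckingham and P. D. Miller, \emph{The sine-Gordon equation in the semiclassical limit: critical behavior near a separatrix}, J. Anal. Math. \textbf{118} (2012), 397--492; arXiv:1106.5716.
\bibitem{BM14} R. J. Buckingham and P. D. Miller, \emph{Large-degree asymptotics of rational Painlev\'e-II functions. I}, arXiv:1310.2276.
\bibitem{BM15} R. J. Buckingham and P. D. Miller, \emph{Large-degree asymptotics of rational Painlev\'e-II functions. II}, arXiv:1406.0826.
\bibitem{CHT} O. Costin, M. Huang and S. Tanveer, \emph{Proof of the Dubrovin conjecture and analysis of the tritronqu\'ee solutions of $P_I$}, Duke Math. J. \textbf{163} (2014), 665--704.
\bibitem{Dubrovin} B. Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour}, Comm. Math. Phys. \textbf{267} (2006), 117--139.
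\bibitem{DS} W.-P. D\"ull and G. Schneider, \emph{Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation}, J. Nonlinear Sci. \textbf{19} (2009), 453--466.
\bibitem{FOU} S. Fukutani, K. Okamoto and H. Umemura, \emph{Special polynomials and the Hirota bilinear relations of the second and the fourth Painlev\'e equations}, Nagoya Math. J. \textbf{159} (2000), 179--200.
\bibitem{HJL} S. He, Y. Jiang and J. Liu, \emph{Toda chain from the kink-antikink lattice}, arXiv:1605.06867.
\bibitem{JKL} J. Jendrej, M. Kowalczyk and A. Lawrie, \emph{Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line}, arXiv:1911.02064.
\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Dynamics of kink clusters for scalar fields in dimension 1+1}, arXiv:2303.11297.
\bibitem{JMMP} C. K. R. T. Jones, R. Marangell, P. D. Miller and R. G. Plaza, \emph{Spectral and modulational stability of periodic wavetrains for the nonlinear Klein-Gordon equation}, arXiv:1312.1132.
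\bibitem{Kametaka} Y. Kametaka, \emph{On poles of the rational solution of the Toda equation of Painlev\'e-II type}, Proc. Japan Acad. Ser. A \textbf{59} (1983), 358--360.
\bibitem{LuM} B.-Y. Lu and P. D. Miller, \emph{Universality near the gradient catastrophe point in the semiclassical sine-Gordon equation}, arXiv:1912.09037.
\bibitem{Ovs} L. V. Ovsyannikov, \emph{A singular operator in a scale of Banach spaces}, Dokl. Akad. Nauk SSSR \textbf{163} (1965), 819--822.
\bibitem{ZF} G. M. Zaslavsky and N. N. Filonenko, \emph{Stochastic instability of trapped particles and conditions of applicability of the quasi-linear approximation}, Soviet Phys. JETP \textbf{27} (1968), 851--857.
\end{thebibliography}
\end{document}
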